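\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}{Remark}

\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\len}{\operatorname{length}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}

\begin{document}
\title{On the Hofer geometry of equators in the two-sphere}
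\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this article, we prove the equator conjecture: the space of equators in the two-sphere has infinite diameter in Hofer's metric. In the first part, we bound the number of branch points of a holomorphic multisection by its energy, and use this bound to filter the Floer complex of a Lagrangian link by the mapping classes of its generators. We deduce that the Hamiltonian orbit of every circle in the sphere contains quasi-flats of all dimensions. We also deduce that there are Hamiltonian diffeomorphisms of the sphere arbitrarily far from all maps of zero entropy, which settles the case of the sphere in the conjecture of Polterovich and Shelukhin on autonomous maps. In the second part, we extend quasimorphisms of mapping class groups to Hofer-Lipschitz quasimorphisms of $\Ham(S^2)$. In particular, the Hofer-Lipschitz Calabi quasimorphism of the sphere is not unique.
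\end{abstract}

\section{Introduction}
Let $(S^2,\omega)$ be the two-sphere with an area form of total area one, and let $\|\cdot\|$ be Hofer's norm on the group $\Ham(S^2)$ of Hamiltonian diffeomorphisms. Let $E\subset S^2$ be a smoothly embedded circle and let $\cL(E)$ be its orbit under $\Ham(S^2)$. By a theorem of Chekanov \cite{Chk}, the formula
\begin{equation*}
\delta(E_0,E_1)=\inf\{\|\psi\| : \psi\in\Ham(S^2),\ \psi(E_0)=E_1\}
\end{equation*}
defines a metric on $\cL(E)$. The circle $E$ is called an equator if it bisects the area. The equator conjecture asserts that in this case $\cL(E)$ has infinite diameter; see the problem list in Chapter 14 of \cite{MS}. The corresponding statement was proved for diameters of a disc by M.~Khanevsky \cite{K1}, and for several other classes of Lagrangians by M.~Usher \cite{U}.

In \cite{PS1}, L.~Polterovich and E.~Shelukhin conjecture that every closed symplectic manifold has Hamiltonian diffeomorphisms arbitrarily far from the autonomous ones, and they prove this for surfaces of genus at least four. Other surfaces of positive genus, and the distance to maps of small entropy, are treated in \cite{K2} and \cite{CM}. These arguments use the fundamental group of the surface and do not apply to the sphere.

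Much of what is known about the large scale geometry of $\Ham(S^2)$ comes from Floer theories with several strands. In \cite{C1}, G.~Chen constructs cobordism maps on periodic Floer homology (PFH). These maps yield the Hofer continuity of the PFH spectral invariants, with which Cristofaro-Gardiner, Humili\`ere and Seyfaddini \cite{CHS} found quasi-flats of every dimension in $\Ham(S^2)$. Polterovich and Shelukhin \cite{PS2} independently found infinite dimensional flats, building on \cite{MaS}. A Lagrangian counterpart of PFH, defined in the symmetric product of the surface, was then introduced by Cristofaro-Gardiner, Humili\`ere, Mak, Seyfaddini and Smith \cite{CHMSS}; see \cite{CG} for a survey. It gives many Hofer-Lipschitz quasimorphisms of $\Ham(S^2)$. For the two conjectures above, however, one would like a nonzero quasimorphism of this kind which vanishes on the stabilizer of an equator, or on all autonomous maps. To our knowledge none was available.

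All of these spectral invariants measure the area of the holomorphic curves counted by a cobordism map. Such a curve is also a branched cover of the base of the cobordism, a fact used in Section 7 of \cite{C1} to bound its genus. It therefore has a monodromy, in which each branch point contributes a half twist, just as each critical point of a Lefschetz fibration contributes a Dehn twist.

The aim of this article is to prove both conjectures for the sphere by keeping track of this monodromy. We work in the model of \cite{CHMSS}, where each branch point costs a fixed amount $\eta>0$ of energy. Firstly, we attach a mapping class to every generator of the Floer complex. We show that if any $\eta$-Lipschitz function of this class is added to the action, then the result is still a filtration. Secondly, we take this function to be a distance function. This shows that the braid of a map which preserves a suitable family of discs survives a perturbation of any size, up to a number of half twists proportional to the Hofer distance. Both conjectures follow. Finally, we take the function to be a quasimorphism and obtain new quasimorphisms of $\Ham(S^2)$.

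We close with the work nearest to ours. The Lagrangian torus, the weight $\eta$ and the count of discs in Section \ref{sec:sym} are due to \cite{CHMSS}; we include proofs in the form that we need. Morabito \cite{Mo}, following a question of Le Roux, bounded the Hofer norm of a map preserving a link by the linking number of its braid, and Trifa \cite{Tr} applied this to spaces of links in the disc. Stability of braids under small perturbations was proved by Alves and Meiwes \cite{AM}, Hutchings \cite{H} and Chen \cite{C2}; see also \cite{AMS}. Gambaudo and Ghys \cite{GG} obtained quasimorphisms of $\Ham(S^2)$ by averaging quasimorphisms of braid groups, a procedure which gives no control of Hofer's norm. Our way of bounding a quasimorphism by the entropy follows Brandenbursky and Marcinkowski \cite{BM}. We also recall that Y.~Jia and R.~Webb have used actions on hyperbolic graphs of curves to obtain an analogue of the equator conjecture for fragmentation metrics.

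\section{Preliminaries}
This section fixes the notation needed to state the results.

\subsection{Hofer's metric}
A Hamiltonian on $S^2$ is a smooth function $H:[0,1]\times S^2\to\mathbb{R}$ such that each $H_t$ has mean zero, and $H_t=0$ for $t$ near $0$ and $1$. Its flow is $\phi_H^t$, and we say that $H$ generates $\phi^1_H$. Put
\begin{equation*}
\|H\|=\int_0^1(\max H_t-\min H_t)\,dt,\qquad \|\phi\|=\inf_{\phi_H^1=\phi}\|H\|,\qquad d_H(\phi,\theta)=\|\theta\phi^{-1}\|.
\end{equation*}
The metric $d_H$ is bi-invariant. Hence $\delta$ is invariant under $\Ham(S^2)$, and
\begin{equation}\label{e:biinv}
d_H(\phi_1\cdots\phi_n,\theta_1\cdots\theta_n)\le\sum_i d_H(\phi_i,\theta_i).
\end{equation}
The concatenation $H\cdot H'$ equals $2H_{2t}$ for $t\le\frac12$ and $2H'_{2t-1}$ for $t\ge\frac12$. It generates $\phi^1_{H'}\phi^1_H$. The reverse $\overline{H}_t=-H_{1-t}$ generates $(\phi^1_H)^{-1}$. We use the same notation on other manifolds. Recall that every diffeomorphism of $S^2$ which preserves $\omega$ is Hamiltonian.

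\subsection{Configurations of discs and mapping classes}
\begin{definition}
An admissible configuration $\cD$ consists of an even number $k\ge6$ of disjoint, smoothly embedded closed discs $D_1,\dots,D_k\subset S^2$ with the same area $A>\frac{1}{k+1}$. Its weight is
\begin{equation}\label{e:eta}
\eta=\frac{(k+1)A-1}{2k-2}>0.
\end{equation}
A circle $E$ separates $\cD$ if it misses the discs and has at least two of them on each side. The group of $\phi\in\Ham(S^2)$ with $\phi(D_i)=D_i$ for all $i$ is denoted by $\Stab(\cD)$.
\end{definition}
Note that $kA<1$, and therefore $\eta<\frac{1}{60}$.

Let $X=\Sym^k(S^2)$ be the space of unordered $k$-tuples of points, and let $\Delta\subset X$ be the set of tuples with a repeated point. Write $L_i=\partial D_i$. Since the discs are disjoint, the products
\begin{equation*}
T=L_1\times\dots\times L_k\ \subset\ K=D_1\times\dots\times D_k
\end{equation*}
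embed in $X\setminus\Delta$. Fix a point $p_i$ in the interior of each $D_i$ and put $p=\{p_1,\dots,p_k\}$.

Let $G$ be the mapping class group of the sphere with the marked points $p_i$, which may be permuted. It is generated by half twists, and all of these are conjugate to a single element $\sigma$ or to $\sigma^{-1}$ (see \cite{FM}). Let $|g|$ be the least number of conjugates of $\sigma^{\pm1}$ with product $g$. Then $\dist(g,h)=|g^{-1}h|$ is a bi-invariant metric on $G$.

A loop in $X\setminus\Delta$ based at $p$ extends to an isotopy of $S^2$, and the end of this isotopy defines an element of $G$. Since $K$ is contractible, a path $x$ in $X\setminus\Delta$ with both ends in $K$ can be closed up inside $K$, uniquely up to homotopy. Thus it defines a class $\bb(x)\in G$. The class of a concatenation is the product of the classes, and $\bb(x)$ is locally constant in $x$.

Let $\theta\in\Ham(S^2)$, and let $y\in K$ satisfy $\theta(y)\in K$. We write $\bb(\theta,y)$ for the class of the path $\phi^t_H(y)$, where $H$ generates $\theta$. Choose disjoint open discs $U_i\supset D_i$. For each $y\in K$, choose an isotopy supported in $\bigcup U_i$ whose end $h_y$ takes $p$ to $y$. Then
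\begin{equation}\label{e:b}
\bb(\theta,y)=[\,h_{\theta(y)}^{-1}\circ\theta\circ h_y\,],
\end{equation}
so this class does not depend on $H$.

If $\phi\in\Stab(\cD)$, then $\bb(\phi,y)$ is independent of $y\in K$. This gives a homomorphism $\bb:\Stab(\cD)\to G$. Its image is the pure mapping class group, which has finite index in $G$. Indeed, that group is generated by Dehn twists about curves missing the discs, and each such twist has an area-preserving representative supported in a thin annulus.

\subsection{Quasimorphisms}
A real function $q$ on a group is a quasimorphism if its defect
\begin{equation*}
\df(q)=\sup_{g,h}|q(gh)-q(g)-q(h)|
\end{equation*}
is finite. It is homogeneous if $q(g^n)=nq(g)$ for all $n\in\mathbb{Z}$. Every quasimorphism lies at bounded distance from its homogenization $\lim q(g^n)/n$. A homogeneous quasimorphism is invariant under conjugation and additive on commuting elements. Consequently, a homogeneous quasimorphism $q$ of $G$ satisfies
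\begin{equation}\label{e:lip}
|q(g)-q(h)|\le\Lip(q)\dist(g,h),\qquad\text{where }\Lip(q):=\df(q)+|q(\sigma)|.
\end{equation}

Let $d_{\mathcal C}$ be the distance in the curve graph of $S^2\setminus p$, and let $i(\cdot,\cdot)$ be the geometric intersection number. There is a constant $c_0$ such that
\begin{equation}\label{e:log}
d_{\mathcal C}(\gamma,\gamma')\le c_0\log\big(2+i(\gamma,\gamma')\big)
\end{equation}
for all vertices $\gamma,\gamma'$. See Lemma 2.1 of \cite{He}, and Section 2 of \cite{Bo} for surfaces with marked points.

\begin{theorem}[Bestvina--Fujiwara \cite{BF}]\label{t:BF}
Let $\cQ$ be the space of homogeneous quasimorphisms $q$ of $G$ for which there is a constant $c_q$ with
\begin{equation*}
|q(g)|\le c_q\, d_{\mathcal C}(\gamma,g\gamma)
\end{equation*}
for all $g\in G$ and all vertices $\gamma$. Then $\cQ$ is infinite dimensional.
\end{theorem}
This is contained in Theorem 1 and Propositions 6 and 11 of \cite{BF}. The independent quasimorphisms constructed there are counting functions on the curve graph. By their definition they are bounded by $d_{\mathcal C}(\gamma_0,g\gamma_0)$, where $\gamma_0$ is a base point. Their homogenizations are therefore bounded by the stable translation length of $g$, which is at most $d_{\mathcal C}(\gamma,g\gamma)$ for every $\gamma$.

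\section{Statement of the main results}
The first theorem contains the equator conjecture. It makes no assumption on the area enclosed by the circle.

\begin{thm}\label{Thm1}
Let $E\subset S^2$ be a smoothly embedded circle. For every $N\ge1$ there is a quasi-isometric embedding of $\mathbb{Z}^N$ into $(\cL(E),\delta)$. In particular, the space of equators has infinite diameter.
\end{thm}

In the second theorem, $h_{top}$ denotes the topological entropy.

\begin{thm}\label{Thm2}
There exist $\phi\in\Ham(S^2)$ and $c>0$ such that
\begin{equation*}
h_{top}(\theta)+d_H(\theta,\phi^m)\ge cm
\end{equation*}
for all $\theta\in\Ham(S^2)$ and all $m\ge1$. In particular, the Hofer distance from $\phi^m$ to the set of autonomous Hamiltonian diffeomorphisms is at least $cm$.
\end{thm}

The third theorem shows that both phenomena are detected by quasimorphisms.

\begin{thm}\label{Thm3}
Let $\cD$ be an admissible configuration and let $q$ be a homogeneous quasimorphism of $G$. Then there is a homogeneous quasimorphism $Q$ of $\Ham(S^2)$ with the following properties:
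\begin{enumerate}
\item (Extension) $Q(\phi)=q(\bb(\phi))$ for all $\phi\in\Stab(\cD)$.
\item (Hofer continuity) $|Q(\phi)-Q(\theta)|\le k\eta^{-1}\Lip(q)\,d_H(\phi,\theta)$ for all $\phi,\theta$.
\item (Entropy bound) If $q\in\cQ$, then $|Q|\le c_0\,h_{top}$ for some constant $c_0$.
\item (Vanishing) If $q\in\cQ$ and $E$ separates $\cD$, then $Q(\theta)=0$ whenever $\theta$ preserves a circle in $\cL(E)$.
\end{enumerate}
\end{thm}

A Calabi quasimorphism is a homogeneous quasimorphism which restricts to the Calabi homomorphism on the compactly supported Hamiltonian group of every displaceable open set. Entov and Polterovich \cite{EP} constructed a Hofer-Lipschitz one on $\Ham(S^2)$ and left its uniqueness open.

\begin{corollary}\label{c:calabi}
The Hofer-Lipschitz Calabi quasimorphisms of $\Ham(S^2)$ form an affine space of infinite dimension.
\end{corollary}

\begin{remark}
We add two comments on the scope of these results.
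\begin{itemize}
\item Theorems \ref{Thm1} and \ref{Thm2} also hold for the compactly supported Hamiltonian group of an open disc of finite area. To see this, view the disc as the complement of a point of $S^2$. The inclusion of groups does not increase Hofer's norm, and the discs and Dehn twists used in the proofs can be chosen away from that point.
\item The paper \cite{PS1} also asks about the distance to the set of $p$-th powers. We do not address that question.
\end{itemize}
\end{remark}

Theorems \ref{Thm1} and \ref{Thm2} are consequences of the following form of braid stability, in which the perturbation need not be small.

\begin{prop}\label{p:main}
Let $\cD$ be an admissible configuration, $\phi\in\Stab(\cD)$ and $\theta\in\Ham(S^2)$. Then there exists $y\in T$ such that $\theta(y)\in T$ and
\begin{equation*}
\dist\big(\bb(\phi),\bb(\theta,y)\big)\le\frac{k}{\eta}\,d_H(\phi,\theta).
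\end{equation*}
In particular, $\|\phi\|\ge\frac{\eta}{k}|\bb(\phi)|$.
\end{prop}

The remaining sections are arranged as follows. Section \ref{sec:sym} treats the symplectic geometry of $X$ and the Floer homology of $T$. Section \ref{sec:spec} introduces the new filtration. Proposition \ref{p:main} is proved in Section \ref{sec:prop}, and Theorems \ref{Thm1} and \ref{Thm2} in Section \ref{sec:12}. Theorem \ref{Thm3} and Corollary \ref{c:calabi} are proved in Section \ref{sec:3}, which is the only place where the ring structure of Floer homology is needed.

\section{Symmetric product and Floer homology}\label{sec:sym}
We fix an admissible configuration and take $\omega$ to be the Fubini--Study form on $S^2=\mathbb{CP}^1$. By Moser's theorem, any two configurations with the same $k$ and $A$ differ by an element of $\Ham(S^2)$. In proving Proposition \ref{p:main} and Theorem \ref{Thm3} we may therefore assume that the circles $L_i$ are real analytic.

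\subsection{K\"ahler forms on $X$}
Identify $X$ with the projective space of binary forms $P$ of degree $k$, by sending a form to its zeros. Let $J_0$ be the resulting complex structure on $X\cong\mathbb{CP}^k$. The hypersurface $\Delta$ is the zero set of the discriminant $\Disc(P)$, which is homogeneous of degree $2k-2$. The product form on $(S^2)^k$ descends to a K\"ahler form $\omega_X$ on $X\setminus\Delta$.

\begin{lemma}\label{l:kahler}
Let $V$ be an open neighborhood of $\Delta$. For every $\rho>0$ one can construct a K\"ahler form $\Omega_\rho$ on $(X,J_0)$ such that:
\begin{enumerate}
\item $\Omega_\rho=\omega_X$ outside a compact subset of $V$.
\item A line has $\Omega_\rho$-area $1+(2k-2)\rho$.
\item Let $\Omega_\rho$ and $\Omega_{\rho'}$ be any two forms given by the construction, where $\rho=\rho'$ is allowed. If $u$ is a smooth map from a compact oriented surface to $X$ which sends the boundary outside $V$, then
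\begin{equation*}
\int u^*(\Omega_\rho-\Omega_{\rho'})=(\rho-\rho')\,u\cdot\Delta.
\end{equation*}
\end{enumerate}
\end{lemma}
\begin{proof}
Write $dd^c=\frac{i}{\pi}\partial\bar\partial$. If $P=l_1\cdots l_k$ is a product of linear forms, put $\nu(P)=\prod_j|l_j|$, using the standard Hermitian norm. The function $\nu$ is continuous, positive for $P\ne0$, and homogeneous of degree one. It is smooth where $\Disc\ne0$, and there $dd^c\log\nu=\omega_X$. Fix also a Hermitian norm $|P|$ on the space of forms, and put $\omega_{FS}=dd^c\log|P|$.

Choose a smooth convex function $M(v,w)$ which is nondecreasing in each variable, satisfies $M(v+c,w+c)=M(v,w)+c$, and equals $\max(v,w)$ when $|v-w|\ge1$. For a constant $C$, define
\begin{equation*}
\Psi_\rho=M\Big(\log\nu+\rho\log|\Disc|,\ \big(1+(2k-2)\rho\big)\log|P|-C\Big).
\end{equation*}
The two arguments have the same homogeneity, so their difference is a function on $X\setminus\Delta$. This function tends to $-\infty$ at $\Delta$. If $C$ is large, it exceeds $1$ outside a compact subset of $V$. Hence $\Omega_\rho=dd^c\Psi_\rho$ is a smooth form on $X$ with the first two properties. By convexity of $M$,
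\begin{equation*}
\Omega_\rho\ge (\partial_vM)\,\omega_X+(\partial_wM)\big(1+(2k-2)\rho\big)\omega_{FS}.
\end{equation*}
The coefficients $\partial_vM$ and $\partial_wM$ are nonnegative with sum one, so $\Omega_\rho$ is K\"ahler.

Finally, $\Psi_\rho-\Psi_{\rho'}-(\rho-\rho')\log|\Disc|$ is an integrable function on $X$ with compact support in $V$. By the Poincar\'e--Lelong formula, $\Omega_\rho-\Omega_{\rho'}$ represents $\rho-\rho'$ times the dual of $\Delta$ in the compactly supported cohomology of $V$. This is the third property.
\end{proof}

From now on $V$ is disjoint from $K$, and we write $\Omega=\Omega_\eta$.

\subsection{Branch points and monodromy}
A holomorphic map $u:S\to X$ determines the multisection $\{(z,w):w\in u(z)\}$ of $S\times S^2\to S$. Its branch points lie over $u^{-1}(\Delta)$. Let $\mathbb{D}$ denote the closed unit disc.

\begin{lemma}\label{l:mono}
Let $u:\mathbb{D}\to X$ be continuous, with $u(\partial\mathbb{D})\cap\Delta=\emptyset$ and $u(1)\in K$. Suppose that $u$ is $J_0$-holomorphic on a neighborhood of $u^{-1}(\Delta)$. Then $|\bb(u|_{\partial\mathbb{D}})|\le u\cdot\Delta$.
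\end{lemma}
\begin{proof}
Locally $u^{-1}(\Delta)$ is the zero set of a holomorphic function. Its accumulation points therefore form an open and closed subset of $\mathbb{D}$, which is empty because it misses the boundary. So $u^{-1}(\Delta)$ is finite, and each of its points has positive multiplicity.

Near a point of multiplicity $m$, translate $u$ by a small generic vector in an affine chart. The translated disc meets $\Delta$ transversely in $m$ points, and at each of them the form has exactly one double root and no other repeated root. A small loop about such a point exchanges two roots by a half twist. Hence $\bb(u|_{\partial\mathbb{D}})$ is a product of $u\cdot\Delta$ conjugates of half twists.
\end{proof}

\subsection{Holomorphic discs with boundary on $T$}
Let $D_0$ be the closure of $S^2\setminus\bigcup_{i\ge1}D_i$, and fix $p_0$ in its interior. For $w\notin\bigcup L_i$, the tuples containing $w$ form a hyperplane $X_w$ disjoint from $T$. For $\beta\in\pi_2(X,T)$ and $0\le j\le k$, put $n_j(\beta)=\beta\cdot X_{p_j}$. This number is unchanged if $p_j$ is replaced by another interior point of $D_j$.

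The group $\pi_2(X,T)\cong\mathbb{Z}^{k+1}$ is generated by the class of a line and the classes $\beta_1,\dots,\beta_k$ of the factors $D_i$ of $K$. The class $\beta_i$ has area $A$, Maslov index $2$ and $n_j(\beta_i)=\delta_{ij}$. A line has Maslov index $2(k+1)$, and all its $n_j$ equal $1$. By Lemma \ref{l:kahler} and (\ref{e:eta}), its area is $(k+1)A$. Therefore the Maslov index $\mu$ and the area are given by
\begin{equation}\label{e:monotone}
\mu(\beta)=2\sum_{j=0}^kn_j(\beta),\qquad\Omega(\beta)=\frac{A}{2}\mu(\beta).
\end{equation}
So $T$ is a monotone Lagrangian torus in $(X,\Omega)$ with minimal Maslov number two. Let $\beta_0$ be the class of a line minus $\sum_{i\ge1}\beta_i$. Then $n_j(\beta_0)=\delta_{0j}$ and $\sum_{i=0}^k\partial\beta_i=0$.

\begin{lemma}[Cf. \cite{CHMSS}]\label{l:discs}
Every $J_0$-holomorphic disc of Maslov index two with boundary on $T$ is regular and lies in one of the classes $\beta_0,\dots,\beta_k$. For each $i$ and each $y\in T$, there is exactly one disc $u$ in the class $\beta_i$ with $u(1)=y$, up to automorphisms of $\mathbb{D}$ fixing $1$.
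\end{lemma}
\begin{proof}
For $w$ in the interior of $D_j$, the number $n_j(u)$ counts the points $z$ with $w\in u(z)$, with positive multiplicities. By (\ref{e:monotone}), a disc of index two lies in some class $\beta_i$.

Suppose that $i\ge1$. No $u(z)$ contains an interior point of $D_0$, so by continuity $u$ takes values in the product $K$. Its $i$-th component is a Riemann map of $D_i$. The other components omit the interiors of their discs, so they are constant. The linearized problem splits into rank one problems of Maslov indices $2,0,\dots,0$, and these are regular.

Suppose that $i=0$. Each interior point $w$ of $D_0$ belongs to $u(z)$ for exactly one $z=\pi(w)$, with multiplicity one. The map $\pi$ is holomorphic by the implicit function theorem. It is also proper as a map to the open disc. Otherwise a nonconstant local branch of the multisection would pass through a point $(z,w)$ with $|z|<1$ and $w\in L_j$. By the open mapping theorem this branch would enter the interior of $D_j$, contradicting $n_j(u)=0$.

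Thus $\pi$ extends analytically over the boundary and has positive degree on every $L_j$. Since $\pi^{-1}(z)\subset u(z)$, its total degree is at most $k$. So it has degree one on every $L_j$, and $u(z)=\pi^{-1}(z)$. Conversely, every such $\pi$ defines a disc in the class $\beta_0$. By the theorem of Bieberbach and Grunsky \cite{Gr}, given one point on each $L_j$, there is a proper holomorphic map $\pi:D_0\to\mathbb{D}$ of degree $k$ sending these points to $1$, and it is unique up to automorphisms of $\mathbb{D}$ fixing $1$.

It remains to prove regularity for $i=0$. The tangent space of $X$ at a divisor $Z$ is $H^0(\mathcal{O}_Z(Z))$. Hence the kernel of the linearized operator consists of the holomorphic sections of the normal bundle of the graph of $\pi$ which satisfy the induced real boundary condition. This bundle pair is $(\pi^*T\mathbb{D},\pi^*T\partial\mathbb{D})$. Its double is a line bundle of degree $2k$ on a closed surface of genus $k-1$. By Riemann--Roch, the kernel has real dimension $k+2$. This equals the Fredholm index, so the cokernel vanishes.
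\end{proof}

\subsection{Review of Lagrangian Floer homology}\label{sec:review}
We use the Floer theory of a closed monotone Lagrangian with $\mathbb{Z}_2$ coefficients. See \cite{Oh}, \cite{BC1} and \cite{LZ}.

A Hamiltonian $F:[0,1]\times X\to\mathbb{R}$ is called admissible if it vanishes near $\Delta$ and for $t$ near $0$ and $1$. A family of almost complex structures is called admissible if it equals $J_0$ on a fixed neighborhood of $\Delta$ and is compatible with $\omega_X$ on $X\setminus\Delta$. Given admissible data, we always take $V$ so small that $F=0$ and $J=J_0$ on $V$. Then $J$ is compatible with all the forms $\Omega_\rho$.

The Hamiltonian vector field is defined by $\Omega(X_F,\cdot)=-dF$. A chord is a trajectory $x:[0,1]\to X$ with both ends on $T$. Chords avoid $V$, so $\bb(x)$ is defined. If $\hat x$ is a capping half-disc of $x$, the action is
\begin{equation*}
\cA_F(x,\hat x)=\int_0^1F_t(x(t))\,dt-\int\hat x^*\Omega.
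\end{equation*}
Cappings of equal area are identified, and we usually omit them from the notation. We call $F$ nondegenerate if $\phi_F^1(T)$ is transverse to $T$. In this case the capped chords form a basis of a $\mathbb{Z}$-graded vector space $CF_*(F)$, which is finite dimensional in each degree. We need the following standard facts, where $\cE(u)=\int\Omega(\partial_su,J\partial_su)\,ds\,dt$ is the energy.

\begin{enumerate}[label=\textbf{F.\arabic*}]
\item\label{F1} The differential counts strips $u$ with boundary on $T$ which solve
\begin{equation*}
\partial_su+J(\partial_tu-X_F)=0.
\end{equation*}
A strip from $x$ to $x'$ satisfies $\cA_F(x')=\cA_F(x)-\cE(u)$.

\item\label{F2} The continuation map from $F$ to $F'$ counts strips for the linear interpolation between them. A strip from $x$ to $x'$ satisfies
\begin{equation*}
\cA_{F'}(x')\le\cA_F(x)-\cE(u)+\int_0^1\max(F'_t-F_t)\,dt.
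\end{equation*}
These maps identify all the Floer homologies with a single graded space $QH_*(T)$, the quantum homology of $T$.

\item\label{F3} The product $CF_*(F_1)\otimes CF_*(F_2)\to CF_*(F_1\cdot F_2)$ counts solutions of Floer's equation for $F_1\cdot F_2$ on a strip slit along $(-\infty,0]\times\{\frac12\}$, with boundary on $T$. A solution from $(x_1,x_2)$ to $x'$ satisfies
\begin{equation*}
\cA_{F_1\cdot F_2}(x')=\cA_{F_1}(x_1)+\cA_{F_2}(x_2)-\cE(u).
\end{equation*}
The induced product $*$ on $QH_*(T)$ is associative, has degree $-k$, and has a unit $[T]$ of degree $k$.

\item\label{F4} Reversing the chords changes the sign of the action and identifies $CF_{k-*}(\overline F)$ with the dual complex of $CF_*(F)$.

\item\label{F5} Suppose that $F$ is obtained from a small Morse function on $T$. Then the chords are constant, and with their constant cappings they have degrees between $0$ and $k$. Recapping by a disc of Maslov index $2$ lowers the degree by $2$ and the action by $A$. This operation is denoted by $\mathsf t$.
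\end{enumerate}

Transversality can be achieved with admissible data. Indeed, all the strips and discs involved have boundary on $T$, so it suffices to perturb near $T$. Sphere bubbles have Chern number at least $k+1$, so they are excluded by the index from the moduli spaces that we use. If a Hamiltonian term has to be perturbed in \ref{F2} or \ref{F3}, the resulting error is arbitrarily small and disappears in the limit in all estimates below. By Lemma \ref{l:kahler}, the complexes, the actions and the maps do not change when $V$ shrinks.

The ring $QH_*(T)$ is determined by the following result. See \cite{Cho} and Section 3.3 of \cite{BC2}, and \cite{Sm} for a treatment over an arbitrary ground ring.

\begin{theorem}[Cho, Biran--Cornea]\label{t:cliff}
Let $T$ be a monotone Lagrangian $k$-torus of minimal Maslov number two. For a class $\beta$ of Maslov index two, let $m(\beta)\in\mathbb{Z}_2$ be the number of holomorphic discs in this class whose boundary passes through a generic point. Suppose that $\sum_\beta m(\beta)\partial\beta=0$ in $H_1(T;\mathbb{Z}_2)$. Then a basis $e_1,\dots,e_k$ of $H^1(T;\mathbb{Z}_2)$ defines classes in $QH_{k-1}(T)$ with the following properties:
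\begin{enumerate}
\item The products $e_I=e_{i_1}*\dots*e_{i_l}$ with $i_1<\dots<i_l$, including $e_\emptyset=[T]$, form a basis of $QH_*(T)$ over $\mathbb{Z}_2[\mathsf t,\mathsf t^{-1}]$.
\item $e_i*e_j+e_j*e_i=\sum_\beta m(\beta)\,e_i(\partial\beta)\,e_j(\partial\beta)\,\mathsf t[T]$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:simple}
For our torus, $[T]\ne0$. Moreover, if $b\in QH_0(T)$ is nonzero, then $[T]$ is a finite sum of terms $a*b*a'$, where $a$ and $a'$ are homogeneous and $\deg a+\deg a'=3k$.
\end{corollary}
\begin{proof}
Theorem \ref{t:cliff} applies, by Lemma \ref{l:discs} and the relation $\sum_{i=0}^k\partial\beta_i=0$. In particular $[T]\ne0$.

Take the basis $e_i$ dual to $\partial\beta_1,\dots,\partial\beta_k$. Then $e_i*e_j+e_j*e_i=B_{ij}\mathsf t[T]$, where $B_{ij}=1+\delta_{ij}$. Since $k$ is even, $B^2$ is the identity matrix modulo $2$. Put $e_i'=\sum_jB_{ij}e_j$. The operator
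\begin{equation*}
\partial_i(a)=\mathsf t^{-1}(e_i'*a+a*e_i')
\end{equation*}
is a derivation with $\partial_i(e_j)=\delta_{ij}[T]$.

Write $b=\sum c_Ie_I$. Each nonzero $c_I$ is a power of $\mathsf t$, because $b$ is homogeneous. Choose $I$ of maximal size with $c_I\ne0$. Applying the operators $\partial_i$ with $i\in I$ to $b$ gives $c_I[T]$. Expanding the commutators and dividing by $c_I$ gives the required sum. The condition on the degrees holds because $*$ has degree $-k$.
\end{proof}

\section{Spectral invariants via mapping classes}\label{sec:spec}
In this section, $f:G\to\mathbb{R}$ is a function which is $\eta$-Lipschitz with respect to $\dist$. We define the modified action of a capped chord by
\begin{equation*}
\cA_F^f(x)=\cA_F(x)+f(\bb(x)).
\end{equation*}
The chain complexes and the maps between them stay as they are. Only the filtration changes.

\subsection{Energy bound}
The next lemma is the reason why $\cA^f_F$ defines a filtration.

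\begin{lemma}\label{l:energy}
If $u$ is a strip from $x$ to $x'$ as in \ref{F1} or \ref{F2}, then
\begin{equation*}
\eta\dist\big(\bb(x),\bb(x')\big)\le\cE(u).
\end{equation*}
If $u$ is a solution from $(x_1,x_2)$ to $x'$ as in \ref{F3}, then
\begin{equation*}
\eta\dist\big(\bb(x_2)\bb(x_1),\bb(x')\big)\le\cE(u).
\end{equation*}
\end{lemma}
\begin{proof}
Compactify the domain to a disc by adding the asymptotic chords. The boundary loop consists of these chords and of paths in $T\subset K$, so it avoids $V$. On $u^{-1}(V)$ the Hamiltonian term vanishes and $u$ is $J_0$-holomorphic. By Lemma \ref{l:mono}, the distance in the statement is at most $u\cdot\Delta$. It remains to prove that $\cE(u)\ge\eta\,u\cdot\Delta$.

For $0<\rho<\eta$, let $\cE_\rho(u)$ be the energy computed with $\Omega_\rho$ in place of $\Omega$. It is nonnegative, because $J$ is compatible with $\Omega_\rho$. The two energy densities agree outside $u^{-1}(V)$. On $u^{-1}(V)$ they equal $u^*\Omega$ and $u^*\Omega_\rho$. By Lemma \ref{l:kahler},
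\begin{equation*}
\cE(u)\ge\cE(u)-\cE_\rho(u)=\int u^*(\Omega_\eta-\Omega_\rho)=(\eta-\rho)\,u\cdot\Delta.
\end{equation*}
Now let $\rho\to0$.
\end{proof}

\subsection{Definition and properties}
Let $a\in QH_*(T)$ be nonzero and homogeneous, and let $F$ be admissible and nondegenerate. Define
\begin{equation*}
\ell_f(a;F)=\min\Big\{\max_i\cA_F^f(x_i)\ :\ \sum_ix_i\in CF_*(F)\text{ is a cycle representing }a\Big\}.
\end{equation*}
For $f=0$ this is the usual spectral invariant, denoted by $\ell_0$.

\begin{lemma}\label{l:prop}
The function $\ell_f(a;\cdot)$ extends to all admissible Hamiltonians and has the following properties:
\begin{enumerate}
\item (Continuity)
\begin{equation*}
\int_0^1\min(F'_t-F_t)\,dt\le\ell_f(a;F')-\ell_f(a;F)\le\int_0^1\max(F'_t-F_t)\,dt.
\end{equation*}
\item (Spectrality) $\ell_f(a;F)=\cA_F^f(x)$ for some capped chord $x$ of $F$.
\item (Comparison) With $x$ running over the chords of $F$,
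\begin{equation*}
\min_xf(\bb(x))\le\ell_f(a;F)-\ell_0(a;F)\le\max_xf(\bb(x)).
\end{equation*}
\item (Invariance) $\ell_f(a;F)$ is unchanged if the flow is reparametrized in time, or if $F$ is modified outside a neighborhood of $\bigcup_t\phi_F^t(T)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $F$ and $F'$ be nondegenerate, and let $u$ be a continuation strip from $x$ to $x'$. Lemma \ref{l:energy} gives $f(\bb(x'))-f(\bb(x))\le\cE(u)$. Adding this to the inequality in \ref{F2}, we get
\begin{equation*}
\cA^f_{F'}(x')\le\cA_F^f(x)+\int_0^1\max(F'_t-F_t)\,dt.
\end{equation*}
This proves the upper bound in the first property. The lower bound follows by exchanging $F$ and $F'$. Hence $\ell_f(a;\cdot)$ extends by continuity to degenerate Hamiltonians.

For nondegenerate $F$, the second and third properties are immediate from the definition. In general, take nondegenerate $F_n\to F$ in $C^\infty$, all vanishing on a common neighborhood of $\Delta$. Any sequence of chords $x_n$ of $F_n$ has a subsequence converging to a chord $x$ of $F$. Along this subsequence, $\bb(x_n)=\bb(x)$ for large $n$, and the actions converge modulo $A\mathbb{Z}$. So both properties pass to the limit. The minimum and maximum exist because $\bb$ is locally constant on the compact set of chords.

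For the last property we may assume that $F$ is nondegenerate, by continuity. Join the two Hamiltonians by interpolating linearly between the two time parametrizations in the first case, and between the two Hamiltonians in the second case. The set of modified actions is countable and does not change along this path. By continuity and spectrality, $\ell_f$ is constant along it.
\end{proof}

\subsection{Hamiltonians on the sphere}
Let $H$ be a Hamiltonian on $S^2$. The function $\Sym H_t(\{w_1,\dots,w_k\})=\sum_iH_t(w_i)$ is smooth on $X\setminus\Delta$, and its flow moves each $w_i$ by $\phi_H^t$. Choose a smooth function $\chi:X\to[0,1]$ which vanishes near $\Delta$ and equals $1$ near the compact set $\bigcup_t\phi_H^t(T)$. Define
\begin{equation*}
r_f(H)=\ell_f([T];\chi\Sym H)-\ell_0([T];\chi\Sym H).
\end{equation*}
By the invariance property, this number does not depend on $\chi$.

\begin{lemma}\label{l:r}
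For all Hamiltonians $H$ and $H'$ on $S^2$,
\begin{equation}\label{e:rlip}
|r_f(H)-r_f(H')|\le k\|H-H'\|.
\end{equation}
If $H$ generates $\theta$, then $T\cap\theta^{-1}(T)$ is nonempty. With $y$ running over this set,
\begin{equation}\label{e:rcomp}
\min_yf(\bb(\theta,y))\le r_f(H)\le\max_yf(\bb(\theta,y)).
\end{equation}
In particular, $r_f(H)=f(\bb(\theta))$ if $\theta\in\Stab(\cD)$.
\end{lemma}
\begin{proof}
Use the same $\chi$ for $H$ and $H'$. Since $H_t-H'_t$ has mean zero, the function $\chi\Sym(H_t-H'_t)$ takes its values between $k\min(H_t-H'_t)$ and $k\max(H_t-H'_t)$. By continuity, the change in $\ell_f$ and the change in $\ell_0$ lie in a common interval of length $k\|H-H'\|$. This gives (\ref{e:rlip}).

The chords of $\chi\Sym H$ are the paths $\phi_H^t(y)$ with $y\in T\cap\theta^{-1}(T)$. The remaining claims thus follow from spectrality and comparison.
\end{proof}

\section{Proof of Proposition \ref{p:main}}\label{sec:prop}
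\begin{proof}[Proof of Proposition \ref{p:main}]
The function $f(g)=\eta\dist(\bb(\phi),g)$ is $\eta$-Lipschitz. Let $H_1$ generate $\phi$. Given $\varepsilon>0$, let $H_2$ generate $\theta\phi^{-1}$ with $\|H_2\|\le d_H(\phi,\theta)+\varepsilon$. Then $H=H_1\cdot0$ generates $\phi$, the concatenation $H'=H_1\cdot H_2$ generates $\theta$, and $\|H-H'\|=\|H_2\|$.

By Lemma \ref{l:r} we have $r_f(H)=f(\bb(\phi))=0$, and therefore
\begin{equation*}
\eta\min_y\dist\big(\bb(\phi),\bb(\theta,y)\big)\le r_f(H')\le k\big(d_H(\phi,\theta)+\varepsilon\big).
\end{equation*}
The left side does not depend on $\varepsilon$, so we may let $\varepsilon\to0$. The last assertion is the case $\theta=\mathrm{id}$.
\end{proof}

\section{Proofs of Theorems \ref{Thm1} and \ref{Thm2}}\label{sec:12}
\subsection{Separating circles}
\begin{lemma}\label{l:exist}
Every smoothly embedded circle $E\subset S^2$ separates some admissible configuration.
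\end{lemma}
\begin{proof}
Let $\alpha$ and $1-\alpha$ be the areas of the two sides of $E$. Consecutive odd numbers are coprime and $0<\alpha<1$. So there are arbitrarily large even $k$ with $(k+1)\alpha\notin\mathbb{Z}$. Put $j=\lfloor(k+1)\alpha\rfloor$. If $k$ is large, then $2\le j\le k-2$. Moreover,
\begin{equation*}
j<(k+1)\alpha,\qquad k-j<(k+1)(1-\alpha).
\end{equation*}
Hence there is $A>\frac{1}{k+1}$ with $jA<\alpha$ and $(k-j)A<1-\alpha$. Place $j$ disjoint discs of area $A$ on the first side and $k-j$ on the second.
\end{proof}

For an equator, one can take $k=6$ and $\frac17<A<\frac16$, with three discs in each hemisphere.

\begin{lemma}\label{l:curve}
Suppose that $E$ separates $\cD$, and let $q\in\cQ$. There is a constant $c_0$ such that the following hold for all $\theta\in\Ham(S^2)$ and $y\in T\cap\theta^{-1}(T)$:
\begin{enumerate}
\item If $\theta(E)=E$, then $q(\bb(\theta,y))=0$.
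\item $|q(\bb(\theta,y))|\le c_0\log\big(2+\len\theta(E)\big)$.
\end{enumerate}
Consequently, with $y$ running over $T\cap\theta^{-n}(T)$,
\begin{equation}\label{e:entropy}
\limsup_{n\to\infty}\frac1n\max_y|q(\bb(\theta^n,y))|\le c_0\,h_{top}(\theta).
\end{equation}
\end{lemma}
\begin{proof}
The circle $E$ defines a vertex $\gamma$ of the curve graph. Fix a closed annulus around $E$ which misses the discs, and foliate it by parallel circles $E_s$. Choose the discs $U_i$ in (\ref{e:b}) disjoint from this annulus. Then $h_y$ and $h_{\theta(y)}$ are the identity on the annulus, and $\bb(\theta,y)\gamma$ is represented by the curve $h_{\theta(y)}^{-1}(\theta(E))$.

If $\theta(E)=E$, this curve is $E$. The first claim then follows from the definition of $\cQ$.

In general, this curve meets $E_s$ in as many points as $\theta(E)$ does. By the coarea formula, there is an $s$ for which this number is at most a fixed multiple of $\len\theta(E)$. This bounds $i(\gamma,\bb(\theta,y)\gamma)$. The second claim now follows from (\ref{e:log}) and the definition of $\cQ$.

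Finally, Yomdin's theorem \cite{Yo} states that $\limsup\frac1n\log\len\theta^n(E)\le h_{top}(\theta)$ for a $C^\infty$ map $\theta$. This gives (\ref{e:entropy}).
\end{proof}

\subsection{Proof of Theorem \ref{Thm1}}
\begin{proof}
By Lemma \ref{l:exist}, choose an admissible configuration $\cD$ separated by $E$. We first claim that
\begin{equation}\label{e:key}
|q(\bb(\phi))|\le k\eta^{-1}\Lip(q)\,\delta(E,\phi(E))
\end{equation}
for all $q\in\cQ$ and $\phi\in\Stab(\cD)$.

Let $\psi\in\Ham(S^2)$ satisfy $\psi(E)=\phi(E)$. Then $\theta=\psi^{-1}\phi$ preserves $E$, and $d_H(\phi,\theta)=\|\psi\|$. Let $y$ be given by Proposition \ref{p:main}. By Lemma \ref{l:curve}, $q(\bb(\theta,y))=0$. So (\ref{e:lip}) gives
\begin{equation*}
|q(\bb(\phi))|\le\Lip(q)\dist\big(\bb(\phi),\bb(\theta,y)\big)\le k\eta^{-1}\Lip(q)\|\psi\|.
\end{equation*}
Taking the infimum over $\psi$ proves (\ref{e:key}).

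The image of $\bb$ has finite index in $G$, so a homogeneous quasimorphism is determined by its values on this image. By Theorem \ref{t:BF}, the functions $q\circ\bb$ with $q\in\cQ$ form an infinite dimensional space. Hence there are $q_1,\dots,q_N\in\cQ$ and $\phi_1,\dots,\phi_N\in\Stab(\cD)$ with $q_i(\bb(\phi_j))=\delta_{ij}$. For $n\in\mathbb{Z}^N$, put $\Phi_n=\phi_1^{n_1}\cdots\phi_N^{n_N}$. By (\ref{e:biinv}),
\begin{equation*}
\delta(\Phi_m(E),\Phi_n(E))\le d_H(\Phi_m,\Phi_n)\le\sum_i|n_i-m_i|\,\|\phi_i\|.
\end{equation*}
On the other hand, $q_i(\bb(\Phi_m^{-1}\Phi_n))$ differs from $n_i-m_i$ by at most $2N\df(q_i)$. Applying (\ref{e:key}) to $\Phi_m^{-1}\Phi_n$, we obtain
\begin{equation*}
|n_i-m_i|-2N\df(q_i)\le k\eta^{-1}\Lip(q_i)\,\delta(\Phi_m(E),\Phi_n(E))
\end{equation*}
for each $i$. Thus $n\mapsto\Phi_n(E)$ is a quasi-isometric embedding.
\end{proof}

\subsection{Proof of Theorem \ref{Thm2}}
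\begin{proof}
Fix an admissible configuration $\cD$ and a circle which separates it. As above, choose $q\in\cQ$ and $\phi\in\Stab(\cD)$ with $q(\bb(\phi))=1$. By (\ref{e:biinv}), $d_H(\phi^{mn},\theta^n)\le n\,d_H(\phi^m,\theta)$. Apply Proposition \ref{p:main} to $\phi^{mn}$ and $\theta^n$. Together with (\ref{e:lip}), it gives a point $y_n\in T\cap\theta^{-n}(T)$ such that
\begin{equation*}
mn=q(\bb(\phi^{mn}))\le|q(\bb(\theta^n,y_n))|+nk\eta^{-1}\Lip(q)\,d_H(\phi^m,\theta).
\end{equation*}
Divide by $n$ and let $n\to\infty$. By (\ref{e:entropy}),
\begin{equation*}
m\le c_0\,h_{top}(\theta)+k\eta^{-1}\Lip(q)\,d_H(\phi^m,\theta).
\end{equation*}
The constants do not depend on $\theta$ or $m$, so this is the required inequality. The last assertion follows because every flow on a closed surface has zero topological entropy \cite{Yg}.
\end{proof}

\section{Proof of Theorem \ref{Thm3}}\label{sec:3}
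If $\Lip(q)=0$, then $q=0$ and we take $Q=0$. Otherwise we rescale $q$ so that $\Lip(q)=\eta$. By (\ref{e:lip}), Section \ref{sec:spec} applies with $f=q$, and $\df(q)\le\eta$.

\subsection{The quasimorphism property}
The proof of the next lemma adapts the duality argument of Entov and Polterovich \cite{EP}. Corollary \ref{c:simple} takes the place of their assumption that the quantum homology has a field summand.

\begin{lemma}\label{l:qm}
Let $f=q$ or $f=0$, and write $\ell(F)=\ell_f([T];F)$. For all admissible $F_1$ and $F_2$,
\begin{equation*}
|\ell(F_1\cdot F_2)-\ell(F_1)-\ell(F_2)|\le4.
\end{equation*}
\end{lemma}
\begin{proof}
We proceed in four steps.

\textbf{Step 1:} Let $u$ be a solution from $(x_1,x_2)$ to $x'$ as in \ref{F3}. By Lemma \ref{l:energy} and $\df(f)\le\eta$,
\begin{equation*}
f(\bb(x'))\le f(\bb(x_2)\bb(x_1))+\cE(u)\le f(\bb(x_1))+f(\bb(x_2))+\eta+\cE(u).
\end{equation*}
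Add this to the identity in \ref{F3}. It follows that
\begin{equation}\label{e:triangle}
\ell_f(a_1*a_2;F_1\cdot F_2)\le\ell_f(a_1;F_1)+\ell_f(a_2;F_2)+\eta
\end{equation}
whenever $a_1*a_2\ne0$. By continuity, this holds for degenerate Hamiltonians as well.

\textbf{Step 2:} A constant chord has trivial mapping class, and $f$ vanishes on the trivial class. So \ref{F5} implies that every nonzero $a\in QH_d(T)$ satisfies
\begin{equation}\label{e:zero}
\frac{(d-k)A}{2}\le\ell_f(a;0)\le\frac{dA}{2}.
\end{equation}
For $s\in[0,1]$, every chord of $(sF)\cdot\overline{(sF)}$ runs along a path and then returns along the same path. Its mapping class is trivial and its actions lie in $A\mathbb{Z}$. By continuity and spectrality, $\ell(F\cdot\overline F)=\ell(0)$, which is nonnegative by (\ref{e:zero}). Then (\ref{e:triangle}) gives
\begin{equation}\label{e:lower}
\ell(F)+\ell(\overline F)\ge-\eta.
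\end{equation}

\textbf{Step 3:} Let $F$ be nondegenerate. By \ref{F1} and Lemma \ref{l:energy}, the generators with $\cA_F^f<\ell(F)$ span a subcomplex. By the definition of $\ell(F)$, the class $[T]$ is nonzero in the homology of the quotient complex. Hence there is a cocycle which pairs nontrivially with $[T]$ and is supported on generators with $\cA_F^f\ge\ell(F)$.

Reversing a chord inverts its mapping class, and $f(g^{-1})=-f(g)$. So the identification in \ref{F4} changes the sign of the modified action. The cocycle therefore defines a nonzero class $b\in QH_0(T)$ with
\begin{equation*}
\ell_f(b;\overline F)\le-\ell(F).
\end{equation*}
Write $[T]=\sum_ia_i*b*a_i'$ as in Corollary \ref{c:simple}, omitting the terms which vanish. The spectral invariant of a sum is at most the largest spectral invariant of its terms. Also, $(0\cdot\overline F)\cdot0$ is a reparametrization of $\overline F$. Applying (\ref{e:triangle}) twice and then (\ref{e:zero}), we get
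\begin{equation*}
\ell(\overline F)\le\ell_f(b;\overline F)+\frac{3kA}{2}+2\eta.
\end{equation*}
Since $kA<1$, we conclude that
\begin{equation}\label{e:upper}
\ell(F)+\ell(\overline F)\le\frac32+2\eta.
\end{equation}
This extends to degenerate $F$ by continuity.

\textbf{Step 4:} By (\ref{e:triangle}), $\ell(F_1\cdot F_2)\le\ell(F_1)+\ell(F_2)+\eta$. The reverse of $F_1\cdot F_2$ is $\overline{F_2}\cdot\overline{F_1}$. Using (\ref{e:lower}), (\ref{e:triangle}) and (\ref{e:upper}) in turn, we get
\begin{align*}
\ell(F_1\cdot F_2)&\ge-\ell(\overline{F_2}\cdot\overline{F_1})-\eta\ge-\ell(\overline{F_1})-\ell(\overline{F_2})-2\eta\\
&\ge\ell(F_1)+\ell(F_2)-3-6\eta.
\end{align*}
As $\eta<\frac1{60}$, the lemma follows.
\end{proof}

\subsection{Construction of $Q$}
\begin{proof}[Proof of Theorem \ref{Thm3}]
Given Hamiltonians $H_1$ and $H_2$ on $S^2$, choose a single cut-off function $\chi$ for $H_1$, $H_2$ and $H_1\cdot H_2$. Lemma \ref{l:qm} gives
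\begin{equation}\label{e:rqm}
|r_q(H_1\cdot H_2)-r_q(H_1)-r_q(H_2)|\le8.
\end{equation}
By Lemma \ref{l:r}, $r_q$ vanishes on every Hamiltonian which generates the identity. Suppose that $H$ and $H'$ generate the same map. Applying (\ref{e:rqm}) to $H\cdot\overline{H'}$ and to $H'\cdot\overline{H'}$, we find $|r_q(H)-r_q(H')|\le16$.

So if we choose one Hamiltonian for each element of $\Ham(S^2)$, then $r_q$ becomes a quasimorphism. Let $Q$ be its homogenization. There is a constant $c_1$ such that
\begin{equation}\label{e:Qr}
|Q(\phi_H^1)-r_q(H)|\le c_1\qquad\text{for every }H.
\end{equation}
We now check the four properties.
\begin{enumerate}
\item Let $\phi\in\Stab(\cD)$. By (\ref{e:Qr}) and Lemma \ref{l:r}, $|Q(\phi^n)-q(\bb(\phi)^n)|\le c_1$. Divide by $n$ and let $n\to\infty$.

\item Since $r_q(0)=0$, the inequalities (\ref{e:rlip}) and (\ref{e:Qr}) give $|Q(\psi)|\le k\|\psi\|+c_1$ for all $\psi$. Take $\psi=\theta^n\phi^{-n}$. By (\ref{e:biinv}),
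\begin{equation*}
n|Q(\phi)-Q(\theta)|\le kn\,d_H(\phi,\theta)+c_1+\df(Q).
\end{equation*}
Dividing by $n$ gives the Lipschitz constant $k$, which equals $k\eta^{-1}\Lip(q)$ in our normalization.

\item By (\ref{e:rcomp}) and (\ref{e:Qr}),
\begin{equation}\label{e:Qbound}
n|Q(\theta)|\le c_1+\max_y|q(\bb(\theta^n,y))|.
\end{equation}
The entropy bound follows from (\ref{e:entropy}), applied with any circle which separates $\cD$.

\item Since $Q$ is invariant under conjugation, we may assume that $\theta(E)=E$. By Lemma \ref{l:curve}, the last term of (\ref{e:Qbound}) vanishes for every $n$. Hence $Q(\theta)=0$.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:calabi}]
Choose $\cD$ separated by an equator. By the extension property and Theorem \ref{t:BF}, the quasimorphisms $Q$ associated with $q\in\cQ$ span an infinite dimensional space. All of them are Hofer-Lipschitz. It suffices to show that $Q(\phi)=0$ whenever $\phi$ has compact support in a displaceable open set, for then any element of this space can be added to the quasimorphism of \cite{EP}.

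Such a $\phi$ is a commuting product of finitely many maps, each supported in a connected, compact, displaceable subsurface $S$. So we may assume that there is only one factor. Let $\psi$ displace $S$. Then $\psi(S)$ lies in a component $B$ of $S^2\setminus S$, and $B$ is an open disc. The closed disc $S^2\setminus B$ misses $\psi(S)$, so it lies in $\psi(B')$ for some component $B'$ of $S^2\setminus S$. Thus the areas of $B$ and $B'$ add up to more than one, and one of these two discs contains an equator. The map $\phi$ fixes this equator, so $Q(\phi)=0$ by the vanishing property.
\end{proof}

\end{document}
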